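\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tRe}{\operatorname{Re}}
\newcommand{\tIm}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Simple critical zeros of a large orthogonal family]{Simple critical zeros of a large orthogonal family of automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
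We prove unconditionally that at least $93.2\%$ of the zeros of the $L$-functions of newforms of fixed weight, trivial nebentypus and square-free level are simple and lie on the critical line, on logarithmic average over the level. The main ingredient is a large sieve inequality with asymptotic constant $1$ for this family, for Dirichlet polynomials almost as long as the square of the level.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the zeros of $L$-functions in a family. The strongest confirmations of the predictions of Katz and Sarnak \cite{KaSa} over $\mathbb Q$ come from the family of holomorphic newforms of varying level. Baluyot, Chandee and Li \cite{BCL} found its one-level density for test functions with Fourier support in $(-4,4)$, Chandee, Lee and Li \cite{CLL} found the centered moments, and Chandee, Li and Milinovich \cite{CLM} separated the even and odd forms for support in $(-3,3)$. All of this work assumes the Generalized Riemann Hypothesis (GRH). We ask how much of that hypothesis can be proved for the family, a question raised in \cite{BCL}.

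Fix an even integer $k\ge2$. Let $\cH_k(q)$ be the set of normalized Hecke newforms of weight $k$ for $\Gamma_0(q)$. For $f\in\cH_k(q)$ and $\tRe s>1$, put
\[
L(s,f)=\sum_{n\ge1}\frac{\lambda_f(n)}{n^s}=\prod_p\Big(1-\frac{\lambda_f(p)}{p^s}+\frac{\chi_0(p)}{p^{2s}}\Big)^{-1},
\]
where $\chi_0$ is the principal character modulo $q$. We write the nontrivial zeros as $\frac12+i\gamma$, with $\gamma$ possibly complex. Let $N_f(T)$ count the zeros with $|\tRe\gamma|\le T$, with multiplicity, and let $N_f^*(T)$ count those which are simple and on the critical line.

There are about $q$ newforms of level $q$, so the weight $q^{-2}$ gives equal mass to all dyadic ranges of levels. For $\Omega>1$ we define
\[
\av{x_f}=\frac1{\mathcal M}\sumb_{Q<q\le\Omega Q}\frac1{q^2}\sum_{f\in\cH_k(q)}x_f,
\]
where $\flat$ restricts the sum to square-free $q$ and $\mathcal M$ is chosen so that $\av1=1$. No harmonic weights are used.

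\begin{thm}\label{thm:main}
There is a constant $\Omega_0=\Omega_0(k)$ with the following property. Let $\Omega\ge\Omega_0$ be fixed, and let $T=T(Q)$ satisfy $(\log Q)^{12}\le T\le Q^{o(1)}$. Then, unconditionally,
\[
\liminf_{Q\to\infty}\frac{\av{N_f^*(T)}}{\av{N_f(T)}}\ge0.932 .
\]
\end{thm}

Theorem \ref{thm:main} rests on the following large sieve inequality. Its constant is asymptotically $1$, and it allows sequences almost as long as the size $Q^2$ of the family.

\begin{prop}\label{prop:main}
Let $\epsilon>0$ and $0<\delta<1/10$. There are a square-free integer $P$ and a constant $\Omega_0$ such that the following holds for each fixed $\Omega\ge\Omega_0$ and all large $Q$. There is a set $\cG$ of newforms with $\av{\one_\cG}\ge1-\epsilon$ such that
\[
\Big\langle\one_\cG(f)\,\Big|\sum_na_n\lambda_f(n)\Big|^2\Big\rangle\le(1+\epsilon)\sum_n|a_n|^2
\]
for every $N\le Q^{2-\delta}$ and every complex sequence $(a_n)$ supported on the integers $n\in[N,e^2N]$ coprime to $P$.
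\end{prop}

For a single modular $L$-function, Hafner \cite{Haf} showed that a positive proportion of the zeros are on the critical line. Conrey, Iwaniec and Soundararajan \cite{CIS1,CIS2} combined Levinson's method with their asymptotic large sieve to show that at least $56\%$ of the zeros of Dirichlet $L$-functions are simple and critical on average. Twists of a fixed $GL(2)$ or $GL(3)$ form are considered there and in \cite{CKLT}. In 2026, Alp\"oge and Furman \cite{AF}, using Claude, removed the Riemann Hypothesis from Montgomery's argument \cite{Mon} and showed that more than two thirds of the zeros of $\zeta(s)$ are simple and critical. Lamzouri \cite{Lam} gave another proof. We use their method to pass from a pair correlation bound to a count of zeros.

That method needs a mean value estimate with the correct constant. The large sieve for a single level \cite{DI} only reaches length about $q$. This is Montgomery's range, and it leads to a proportion of about two thirds. Proposition \ref{prop:main} doubles the range. The number $0.932$ is the one known under GRH for the simple zeros of Dirichlet $L$-functions averaged over the conductor \cite{CLLR,Sono}.

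The proof of Proposition \ref{prop:main} does not use Kloosterman sums or Kuznetsov's formula. We unfold a Poincar\'e series and reduce to an inequality for the primitive points of a plane lattice. There we switch to the complementary divisor, as in \cite{DFI,CIS1} and in Young's large sieve for rationals \cite{Young}. The terms produced by the switch can be as large as the diagonal, and Young bounds them recursively, with the loss of a factor $Q^\epsilon$. The new point is that, for a suitable weight on the moduli, they have a \emph{definite sign}, up to errors coming from the two ends of the range $(Q,\Omega Q]$. They can therefore be discarded, and no information on the zeros of any $L$-function is needed to do so.

We note two limitations. The argument needs a bounded but large number of dyadic ranges of levels, and we do not prove Theorem \ref{thm:main} for each single range. Also, the theorem says nothing about the central point itself, so it does not improve the non-vanishing results of \cite{CLM}.

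\subsection{Applications to distinct zeros and to the even and odd families}
Let $N_f^d(T)$ be the number of distinct zeros counted by $N_f(T)$, and let $\one_\pm$ be the indicator function of the forms with root number $\pm1$.

\begin{corollary}\label{cor}
Let $T$ be as in Theorem \ref{thm:main}, let $\Omega$ be a sufficiently large constant, and let $Q\to\infty$. Then
\begin{enumerate}
\item $\av{N_f^d(T)}\ge(0.966+o(1))\av{N_f(T)}$;
\item $\av{\one_\pm(f)N_f^*(T)}\ge(0.864+o(1))\av{\one_\pm(f)N_f(T)}$ for each sign;
\item for every large $Q$ there is $Y\in[Q,\Omega Q]$ such that
\[
\sumb_{Y<q\le2Y}\ \sum_{f\in\cH_k(q)}N_f^*(T)\ge0.93\sumb_{Y<q\le2Y}\ \sum_{f\in\cH_k(q)}N_f(T).
\]
\end{enumerate}
\end{corollary}

\section{Notation and Preliminary Results}

The letter $p$ denotes a prime, and $\nu(q)=q\prod_{p\mid q}(1+1/p)$. We put $\ell=\log Q$ and $\cN=T\ell/\pi$. The Mellin transform is $\widetilde w(s)=\int_0^\infty w(y)y^{s-1}\,dy$. Implied constants may depend on $k$, and the dependence on $\Omega$ is mentioned where it matters. We use Deligne's bound freely.

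\subsection{Counting newforms}
For square-free $q$ and $(n,q)=1$, the Eichler--Selberg trace formula gives (see \cite{MS}, and remove the oldforms by M\"obius inversion)
\begin{equation}\label{eq:trace}
\sum_{f\in\cH_k(q)}\lambda_f(n)=\one_{n=\square}\frac{k-1}{12}\frac{\phi(q)}{\sqrt n}+O\big(n^{O(1)}q^{2/3}\big).
\end{equation}
Asymptotically half of the forms have each root number \cite{Mar}. For fixed $\Omega$, \eqref{eq:trace} gives
\begin{equation}\label{eq:mass}
\mathcal M\sim\frac{k-1}{12}\log\Omega\prod_p\Big(1-\frac1p\Big)\Big(1+\frac{p-1}{p^2}\Big).
\end{equation}
Let $\|f\|^2=\int_{\Gamma_0(q)\backslash\mathbb H}|f|^2y^{k-2}\,dx\,dy$ and $c_k=\Gamma(k-1)/(4\pi)^{k-1}$. For square-free $q$ we have \cite[Lemma 2.5]{ILS}
\begin{equation}\label{eq:norm}
\frac{\|f\|^2}{c_k}=\frac{k-1}{12}\,q\,\frac{L(1,\sym^2f)}{\zeta(2)}.
\end{equation}
At $s=1$, the Euler factor of $L(s,\sym^2f)/\zeta(2s)$ equals $1$ if $p\mid q$, and otherwise equals
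\[
\sigma_p(f)=\sum_{j\ge0}\lambda_f(p^{2j})p^{-j}>0.
\]

\begin{lem}\label{lem:weights}
Let $\epsilon>0$, let $p_0$ be large in terms of $\epsilon$, and let $\Omega$ be fixed. Let $\cG$ be the set of forms with
\[
L(1,\sym^2f)\le(1+\epsilon)\zeta(2)\prod_{p\le p_0,\ p\nmid q}\sigma_p(f).
\]
Then $\av{\one_\cG}\ge1-\epsilon$ for all large $Q$.
\end{lem}

\begin{proof}
As the levels are square-free, the $\sym^2f$ are cuspidal and pairwise distinct \cite{Ram}. They satisfy the Ramanujan bound, have the same archimedean component, and have conductors $O(Q^2)$. By \cite[Theorem 2]{KM}, their $L$-functions together have $O(t^cQ^{c(1-\sigma)})$ zeros with real part at least $\sigma\ge3/4$ and height at most $t\ge 2$, for some constant $c$. Hence there is $c'>0$ such that all but $O(Q)$ of them have no zero with $\tRe s\ge1-c'$ and $|\tIm s|\le Q^{c'}$. For these, $L(1,\sym^2f)$ is asymptotic to its Euler product over $p\le\ell^A$, for a suitable constant $A$ (see \cite[\S4]{CM}). Finally,
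\[
\sum_{p_0<p\le\ell^A,\ p\nmid q}\log\sigma_p(f)=\sum_{p_0<p\le\ell^A,\ p\nmid q}\frac{\lambda_f(p^2)}p+O(1/p_0),
\]
and by \eqref{eq:trace} the right side has mean square $O(1/p_0)+o(1)$. The lemma follows from Chebyshev's inequality.
\end{proof}

\subsection{An explicit formula}
Fix an even entire function $b$, non-negative on $\mathbb R$ and of integral $1$, such that $\int b(t)e^{itx}dt$ is supported in $[-1,1]$ and $b(t)\ll\exp(-|\tRe t|^{1/2})$ in every horizontal strip. The square of the Fourier transform of a suitable Gevrey bump function will do. Put $T'=T-\ell^3$ and
\[
h(t)=\int_{-T'}^{T'}b(t-t')\,dt',\qquad g(x)=\frac1{2\pi}\int_{\mathbb R}h(t)e^{itx}\,dt .
\]
Then $0\le h\le1$ on $\mathbb R$, the function $g$ is supported in $[-1,1]$, and $|g|\le g(0)=T'/\pi$. Also $\int g^2\le T/\pi$. For any finite sum, Plancherel's theorem gives
\begin{equation}\label{eq:planch}
\int_{\mathbb R}\Big|\sum_nc_ng(x-\log n)\Big|^2dx=\frac1{2\pi}\int_{\mathbb R}h(t)^2\Big|\sum_nc_nn^{-it}\Big|^2dt .
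\end{equation}
By the mean value theorem of Montgomery and Vaughan \cite{MV},
\begin{equation}\label{eq:MV}
\int_{\mathbb R}h(t)^2\Big|\sum_jc_jj^{-2it}\Big|^2dt\ll\sum_j|c_j|^2(T+j).
\end{equation}

Write $-L'/L(s,f)=\sum_n\Lambda(n)c_f(n)n^{-s}$, so that $|c_f(n)|\le2$ and $c_f(p)=\lambda_f(p)$. Define
\[
\mathcal P_f(x)=\sum_n\frac{\Lambda(n)c_f(n)}{\sqrt n}g(x-\log n),\qquad
\mathscr Z_f(x)=\sum_{|\tRe\gamma|\le T}h(\gamma)e^{i\gamma x}.
\]

\begin{lem}\label{lem:explicit}
Let $q\asymp Q$ and $|x|\le2\ell$. Then $N_f(T)\sim\cN$ and
\[
\mathscr Z_f(x)=g(x)\log q+g_1(x)-\mathcal P_f(x)-\mathcal P_f(-x)+O(Q^{-1}),
\]
where $g_1(0)\ll T\log T$ and $\int|g_1|^2\ll T\log^2T$. In particular $\mathscr Z_f(0)\sim\cN$.
\end{lem}

\begin{proof}
These are the zero counting formula and the explicit formula \cite[Chapter 5]{IK}. Here $g_1$ is defined like $g$, with $h(t)$ multiplied by $2\tRe\frac{\Gamma'}\Gamma(\frac k2+it)-\log4\pi^2$. The zeros with $|\tRe\gamma|>T$ contribute $O(Q^{-1})$, since for them $|e^{i\gamma x}|\le Q$ and $h(\gamma)\ll\exp(-\frac12(|\tRe\gamma|-T')^{1/2})$.
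\end{proof}

\subsection{An inequality for Hermitian operators}
The next lemma is a form of the rank--trace inequality of \cite{AF}. The proof by nested subspaces is modeled on \cite{Lam}. We use the Hilbert--Schmidt norm.

\begin{lem}\label{lem:rank}
Let $A=A_1+A_2$, where $A_1,A_2$ are Hermitian of finite rank. Suppose that $A_1\ge0$ has rank and trace at most $n_1$, and that $A_2$ has at most $n_2$ positive eigenvalues. Then $\|A\|^2\ge4\tr A-3n_1-4n_2$.
\end{lem}

\begin{proof}
Let $E$ be the orthogonal projection onto the positive spectral subspace of $A_2$, and let $E'$ be the projection onto the sum of that subspace and the range of $A_1$. Then $\tr(E+E')^2\le n_1+4n_2$. The form $A$ is non-positive on the kernel of $E'$, so $\tr AE'\ge\tr A$. Moreover $\tr AE\ge\tr A_2E\ge\tr A_2\ge\tr A-n_1$. Now expand $\|A-E-E'\|^2\ge0$.
\end{proof}

\section{A large sieve for primitive lattice points}\label{sec:lattice}

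Let $\mathcal L\subset\mathbb C$ be a lattice of covolume $1$, and let $\mathcal V$ be the set of its primitive vectors, taken up to sign. For $v,v'\in\mathcal V$, the number $r=r(v,v')=|\tIm(\bar vv')|$ is an integer, and it vanishes only if $v=v'$. Each $v$ has a class $[v]$ in the projective line $\mathbb P_q$ of $\mathcal L/q\mathcal L$. This set has $\nu(q)$ elements, and $[v]=[v']$ if and only if $q\mid r$. Define
\begin{equation}\label{eq:K}
K_d(r)=\sum_{e\mid(d,r)}\mu(d/e)\nu(e),\qquad\text{so that}\qquad \one_{q\mid r}=\frac1{\nu(q)}\sum_{d\mid q}K_d(r).
\end{equation}
For $e\mid q$, the operator on $\ell^2(\mathbb P_q)$ which averages over the fibres of $\mathbb P_q\to\mathbb P_e$ has kernel $\nu(e)\one_{e\mid r}/\nu(q)$. These operators are commuting orthogonal projections, and the product of those for $e$ and $e'$ is the one for $(e,e')$. Hence $K_q(r)/\nu(q)$ is the kernel of the orthogonal projection $\Pi_q$ onto the functions which sum to zero on every fibre of $\mathbb P_q\to\mathbb P_{q/p}$, for every $p\mid q$. In particular it is positive semi-definite and bounded by $1$. For $\alpha:\mathcal V\to\mathbb C$ of finite support, put $\|\alpha\|^2=\sum|\alpha(v)|^2$ and
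\[
\cB_q(\alpha)=\frac1{\nu(q)}\sum_{v,v'}K_q(r)\alpha(v)\overline{\alpha(v')}\ \ge0 .
\]

\begin{prop}\label{prop:lattice}
Let $0<\delta<1/10$ and $B>0$, and let $P$ be square-free. Let $Q$ be large in terms of these, and let $\Omega\ge1$. If $\alpha$ is supported on $X\le|v|\le e^BX$, where $e^BX\le Q^{1-\delta}$, then
\[
\sum_{\substack{Q<q\le\Omega Q\\(q,P)=1}}\frac{\cB_q(\alpha)}q\le\Big(\Big(\frac{\phi(P)}P+O(Q^{-\delta/2})\Big)\log\Omega+O(1)\Big)\|\alpha\|^2 .
\]
The implied constants depend only on $\delta$, $B$ and $P$.
\end{prop}

We prove this in \S\ref{sec:prooflattice}, and deduce Proposition \ref{prop:main} from it in \S\ref{sec:transfer}.

\section{Initial Setup for the Proof of Theorem \ref{thm:main}}\label{sec:setup}

Fix small $\epsilon,\delta>0$, and take $P$, $\Omega$ and $\cG$ as in Proposition \ref{prop:main}. Remove from $\cG$ the forms whose level has $\tau(q)>\ell^2$. These have mass $O(1/\ell)$, so that now $\av{\one_\cG}\ge1-2\epsilon$. In this section and the next, implied constants may depend on all of these fixed quantities.

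\begin{prop}\label{prop:primes}
Let $I=[x_0,x_0+\sqrt\ell]$, where $2\le x_0\le(2-2\delta)\ell$. Then, uniformly in $x_0$,
\[
\Big\langle\one_\cG(f)\int_I|\mathcal P_f(x)|^2dx\Big\rangle\le(1+\epsilon)\frac T\pi|I|\big(\min\{x_0,(1+2\delta)\ell\}+o(\ell)\big).
\]
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\varpi_0(\xi)$ be the multiple of $(1-\frac35\xi^2)\one_{|\xi|\le1-\delta}$ with integral $1$. Put $\varpi(u)=\ell^{-1}\varpi_0(u/\ell)$ and $e_\gamma(u)=\varpi(u)^{1/2}e^{i\gamma u}\in L^2(\mathbb R)$. Consider
\[
A=\sum_{|\tRe\gamma|\le T}h(\gamma)\,e_\gamma e_{\bar\gamma}^*,
\]
which is the integral operator with kernel $\sqrt{\varpi(u)\varpi(u')}\,\mathscr Z_f(u-u')$. It is Hermitian, because the multiset of the $\gamma$ is stable under conjugation. With $\psi=\varpi_0*\varpi_0$ we have
\begin{equation}\label{eq:trA}
\tr A=\mathscr Z_f(0)\sim\cN,\qquad\|A\|^2=\frac1\ell\int_{\mathbb R}\psi(x/\ell)|\mathscr Z_f(x)|^2dx .
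\end{equation}

Let $A_1$ be the part of $A$ coming from the $n_1=N_f^*(T)$ simple critical zeros. It is non-negative, with rank and trace at most $n_1$. The remainder $A_2$ is a sum of $n_2$ terms, say, one for each multiple critical zero and one for each pair $\{\gamma,\bar\gamma\}$ with $\gamma\notin\mathbb R$. A term of the first kind has rank at most one. A term of the second kind has the form $ab^*+ba^*=\frac12((a+b)(a+b)^*-(a-b)(a-b)^*)$. So $A_2$ has at most $n_2$ positive eigenvalues, and Lemma \ref{lem:rank} gives
\begin{equation}\label{eq:count0}
3n_1+4n_2\ge4\tr A-\|A\|^2.
\end{equation}
Since $n_1+2n_2\le N_f(T)$, it follows that
\begin{equation}\label{eq:count}
N_f^*(T)\ge4\tr A-2N_f(T)-\|A\|^2=(2+o(1))\cN-\|A\|^2 .
\end{equation}

We bound $\|A\|^2$ with Lemma \ref{lem:explicit} and Minkowski's inequality. The term $g_1$ contributes $o(\cN)$, since $\log T=o(\ell)$. On $|x|\le2$ the prime sums have $O(1)$ terms, and so have $L^2$ norm $O(\sqrt T)$. As $\psi\le\int\varpi_0^2$, this range contributes at most $(\int\varpi_0^2+o(1))\cN$. On $|x|>2$ only $\mathcal P_f(|x|)$ remains. The function $\psi$ is continuous and supported in $[-2+2\delta,2-2\delta]$, so we may cut this range into intervals of length $\sqrt\ell$ and apply Proposition \ref{prop:primes}. The result is
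\begin{equation}\label{eq:HS}
\av{\one_\cG\|A\|^2}\le(C_{\epsilon,\delta}+o(1))\cN,
\end{equation}
where
\[
C_{\epsilon,\delta}=\int\varpi_0^2+(1+\epsilon)\int\psi(\xi)\min\{|\xi|,1+2\delta\}\,d\xi .
\]
For $\omega(\xi)=(1-\frac35\xi^2)\one_{|\xi|\le1}$ one computes
\[
\int\omega=\frac85,\qquad\int\omega^2=\frac{168}{125},\qquad\iint(1-|\xi-\xi'|)_+\,\omega(\xi)\omega(\xi')\,d\xi\,d\xi'=\frac{6143}{5250}.
\]
Since $\min\{|\xi|,1\}=1-(1-|\xi|)_+$, we find that as $\epsilon,\delta\to0$,
\[
C_{\epsilon,\delta}\to1+\frac{25}{64}\Big(\frac{168}{125}-\frac{6143}{5250}\Big)=1+\frac{913}{13440}<1.06794 .
\]
We use \eqref{eq:count} for $f\in\cG$, and $N_f^*(T)\ge0$ for the other forms. This gives $\av{N_f^*(T)}\ge(2-4\epsilon-C_{\epsilon,\delta}+o(1))\cN$, and the theorem follows on fixing $\epsilon$ and $\delta$ small enough. \qed

\section{Proof of Proposition \ref{prop:primes} -- the sums over primes}

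For a sequence $a$, write
\[
S_a(x)=\sum_n\frac{a(n)\lambda_f(n)}{\sqrt n}g(x-\log n).
\]
Let $J$ be the set of $n$ with $x_0-1\le\log n\le x_0+\sqrt\ell+1$. These are the only $n$ that occur for $x\in I$, and they are less than $Q^{2-\delta}$. If $a$ is independent of $f$ and supported on integers coprime to $P$, then Proposition \ref{prop:main}, applied for each $x$, gives
\begin{equation}\label{eq:Sa}
\Big\langle\one_\cG\int_I|S_a(x)|^2dx\Big\rangle\le(1+\epsilon)\frac T\pi\sum_{n\in J}\frac{|a(n)|^2}n .
\end{equation}
By Minkowski's inequality, we may ignore any function whose mean square, in the sense of the left side, is $O(T\ell)$.

Let $\vartheta(n)=\log n$ if $n$ is a prime not dividing $P$, and $\vartheta(n)=0$ otherwise. We may replace $\mathcal P_f$ by $S_\vartheta$. Indeed, by \eqref{eq:planch} and \eqref{eq:MV} the squares of primes contribute $O(T+\ell^2)$. The other omitted terms form a Dirichlet series which converges absolutely on the critical line, and they contribute $O(T)$. By Mertens' theorem,
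\begin{equation}\label{eq:mertens}
\sum_{n\in J}\frac{\vartheta(n)}n=|I|+O(1),\qquad\sum_{n\in J}\frac{\vartheta(n)^2}n=|I|(x_0+o(\ell)).
\end{equation}
This proves the proposition when $x_0\le(1+2\delta)\ell$. From now on we assume $x_0>(1+2\delta)\ell$.

\subsection{An approximation to the primes}
Let $R=e^{x_0}Q^{-1-2\delta}$, so that $1<R<Q$, and let $y_0=\ell^{12}$. Write a square-free integer as $d=d^\flat d^\sharp$, where $d^\flat$ is the product of its prime factors $p\le y_0$. Let $\mathcal R$ be the set of square-free $r\le R$ with $(r,P)=1$ and $r^\flat\le Q^\delta$. With $c_r(n)$ the Ramanujan sum, we use a variant of Heath-Brown's approximation \cite{HB}:
\[
\Lambda_R(n)=\one_{(n,P)=1}\frac P{\phi(P)}\sum_{r\in\mathcal R}\frac{\mu(r)}{\phi(r)}c_r(n)=\one_{(n,P)=1}\sum_{d\mid n}\xi_d .
\]
The coefficients
\[
\xi_d=\frac P{\phi(P)}\,d\mu(d)\sum_{r\in\mathcal R,\ d\mid r}\frac1{\phi(r)}
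\]
are supported on $\mathcal R$ and are $O(\ell^2)$. We have $\xi_1=\log R+o(\ell)$, because the condition $r^\flat\le Q^\delta$ removes at most
\[
\frac1{\delta\ell}\sum_{r\le R}\frac{\mu^2(r)\log r^\flat}{\phi(r)}\ll\sum_{p\le y_0}\frac{\log p}{p-1}\ll\log\ell
\]
from the sum.

For primes $p\in J$ we have $\Lambda_R(p)=\xi_1$. The function $\Lambda_R$ is a combination of additive characters to moduli at most $PR$, and its mean square over a period is also $\xi_1$. By the additive large sieve, the sum of $\Lambda_R(n)^2$ over any interval of length $H$ is at most $(H+O(R^2))\xi_1$. Since $R^2\le e^{x_0}Q^{-\delta}$, partial summation gives $\sum_{n\in J}\Lambda_R(n)^2/n\le(|I|+O(1))\xi_1$. Together with \eqref{eq:mertens}, this shows that
\[
\sum_{n\in J}\frac{(\vartheta(n)-\Lambda_R(n))^2}n\le|I|(x_0-\xi_1+o(\ell))=|I|((1+2\delta)\ell+o(\ell)).
\]
We apply \eqref{eq:Sa} with $a=\vartheta-\Lambda_R$. The proposition then follows from the next lemma.

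\begin{lem}\label{lem:typeI}
We have $\av{\one_\cG\int_I|S_{\Lambda_R}(x)|^2dx}\ll T\ell$.
\end{lem}

\subsection{Proof of Lemma \ref{lem:typeI}}
Let $L^{(P)}(s,f)$ be $L(s,f)$ with the Euler factors at $p\mid P$ removed. Consider the entire function
\[
\mathcal K(s)=L^{(P)}(s,f)\sum_d\frac{\xi_d}{d^s}\prod_{p\mid d^\flat}\Big(\lambda_f(p)-\frac{\chi_0(p)}{p^s}\Big)\prod_{p\mid d^\sharp}\lambda_f(p).
\]
The Euler factor $L_p$ of $L(s,f)$ satisfies $\lambda_f(p)p^{-s}L_p=(L_p-1)+\chi_0(p)p^{-2s}L_p$. Hence for $\tRe s>1$,
\[
\mathcal K(s)=\sum_{(j,q)=1}\sum_m\frac{\beta_j(m)\lambda_f(m)}{(mj^2)^s},\qquad\beta_j(m)=\one_{(m,P)=1}\sum_{d\mid m}\xi_{jd},
\]
where $j\le R$ runs over square-free integers with no prime factor $p\le y_0$. Note that $\beta_1=\Lambda_R$ and $\beta_j(m)\ll\ell^2\tau(m)$. It follows that
\[
\frac1{2\pi}\int_{\mathbb R}h(t)e^{itx}\mathcal K(\tfrac12+it)\,dt=S_{\Lambda_R}(x)+\mathcal E(x),
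\]
where
\[
\mathcal E(x)=\sum_{\substack{j>y_0\\(j,q)=1}}\sum_m\frac{\beta_j(m)\lambda_f(m)}{j\sqrt m}g(x-\log mj^2).
\]
We move the line of integration to $\tIm t=A$, with $A$ a large constant. By the functional equation of $L(s,f)$, and since $dd^\flat\le RQ^\delta$, the integral is
\[
\ll Q^3(Q^{1+\delta}T^2Re^{-x})^A\ll Q^3(T^2Q^{-\delta})^A\ll Q^{-1}\qquad(x\in I).
\]

It remains to bound $\mathcal E$. We may assume $m\le Q^{2-\delta}$, and we split the sum into $O(\ell)$ ranges $M\le m<e^2M$. We write $\one_{(j,q)=1}=\sum_{e\mid(j,q)}\mu(e)$. Cauchy's inequality over the ranges and over $e\mid q$ costs $O(\ell^3)$, because $\tau(q)\le\ell^2$, and afterwards we drop the condition $e\mid q$. Next we apply \eqref{eq:planch}, and then Proposition \ref{prop:main} to the sum over $m$, for each $t$. With \eqref{eq:MV} we obtain
\begin{align*}
\Big\langle\one_\cG\int_I|\mathcal E|^2\Big\rangle&\ll\ell^3\sum_{e\ge1}\sum_{m\le Q^2}\frac1m\int_{\mathbb R}h(t)^2\Big|\sum_{j>y_0,\ e\mid j}\frac{\beta_j(m)}{j^{1+2it}}\Big|^2dt\\
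&\ll\ell^7\sum_{m\le Q^2}\frac{\tau(m)^2}m\sum_{y_0<j\le Q}\frac{\tau(j)(T+j)}{j^2}\ll\ell^{11}\Big(\frac{T\log y_0}{y_0}+\ell^2\Big).
\end{align*}
This is $O(T\ell)$, since $y_0=\ell^{12}\le T$. \qed

\section{Proof of Proposition \ref{prop:main} -- from newforms to lattices}\label{sec:transfer}

It is enough to prove the inequality with $1+O(\epsilon)$ in place of $1+\epsilon$. Take $p_0\ge1/\epsilon$ and $\cG$ as in Lemma \ref{lem:weights}, and let $P=\prod_{p\le p_0}p$. Fix $q_0\mid P$, and consider the square-free levels $q=q_0q_1$ with $(q_1,P)=1$.

\subsection{Inserting the harmonic weight}
Let $\epsilon_1=\epsilon/p_0$. For each $p\mid P$ we choose a finite sum $S_p(f)=\sum_js_{p,j}\lambda_f(p^j)$ with real coefficients.

Suppose $p\nmid q_0$. Then $\sigma_p(f)$ is a positive continuous function of $\lambda_f(p)\in[-2,2]$, with integral $1$ against the Sato--Tate measure, and the $\lambda_f(p^j)$ are the orthonormal polynomials for that measure. By the Weierstrass theorem we can arrange that $S_p(f)^2\ge\sigma_p(f)$ and $\sum_js_{p,j}^2\le1+\epsilon_1$.

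Suppose $p\mid q_0$, so that $\lambda_f(p^{2j})=p^{-j}$. For a large $j_0$ we take
\[
S_p(f)=\Big(\sum_{j\le j_0}p^{-2j}\Big)^{-1}\sum_{j\le j_0}p^{-j}\lambda_f(p^{2j}).
\]
Then $S_p(f)=1$ and $\sum_js_{p,j}^2\le(1+\epsilon_1)(1-p^{-2})$.

As $(a_n)$ is supported on integers coprime to $P$, we can write
\[
\prod_{p\mid P}S_p(f)\sum_na_n\lambda_f(n)=\sum_nb_n\lambda_f(n).
\]
The sequence $(b_n)$ depends on $q_0$ but not on $f$, it is supported on $n\asymp_\epsilon N$, and
\begin{equation}\label{eq:bnorm}
\|b\|^2\le(1+O(\epsilon))\|a\|^2\prod_{p\mid q_0}(1-p^{-2}).
\end{equation}
By \eqref{eq:norm}, the definition of $\cG$ and positivity,
\begin{equation}\label{eq:harm}
\sum_{f\in\cH_k(q)\cap\cG}\Big|\sum_na_n\lambda_f(n)\Big|^2\le(1+\epsilon)\frac{k-1}{12}\,q\sum_{f\in\cH_k(q)}\frac{c_k}{\|f\|^2}\Big|\sum_nb_n\lambda_f(n)\Big|^2 .
\end{equation}

\subsection{Unfolding}
Let $U(y)=y^{k/2}e^{-2\pi y}\one_{[1/C,C]}(y)$, where $C$ is so large that $c_U=\int U(y)^2y^{-2}dy$ satisfies $c_k\le(1+\epsilon)c_U$. For $z=x+iy$ put
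\[
F(z)=\sum_n\frac{b_n}{\sqrt n}U(ny)e^{2\pi inx},\qquad f^\circ(z)=y^{k/2}f(z).
\]
Let $\Gamma=PSL_2(\mathbb Z)$, with fundamental domain $\mathfrak F$ and measure $d\mu=y^{-2}dx\,dy$. For $\gamma\in\Gamma$ with bottom row $(c,d)$, write $(F|\gamma)(z)=(|cz+d|/(cz+d))^kF(\gamma z)$.

The map $\gamma\mapsto v=(cz+d)/\sqrt y$ identifies $\Gamma_\infty\backslash\Gamma$ with the set $\mathcal V$ of the lattice $y^{-1/2}(\mathbb Zz+\mathbb Z)$. It identifies $\Gamma_0(q)\backslash\Gamma$ with $\mathbb P_q$, and $\tIm\gamma z=|v|^{-2}$. Define
\[
\alpha_z(v)=(F|\gamma)(z),\qquad\varphi_f(z,[v])=(f^\circ|\gamma)(z).
\]
Then $\alpha_z$ is supported on $|v|\asymp_\epsilon\sqrt N$. Unfolding to $\Gamma_\infty\backslash\mathbb H$ gives
\[
\int_{\mathfrak F}\|\alpha_z\|^2d\mu=c_U\|b\|^2,\qquad
\int_{\mathfrak F}\sum_v\alpha_z(v)\overline{\varphi_f(z,[v])}\,d\mu=c_U\sum_nb_n\lambda_f(n).
\]
The functions $\varphi_f$ are orthogonal in $L^2(\mathfrak F\times\mathbb P_q)$, with norms $\|f\|$. The trace of a newform to level $q/p$ vanishes, which says that $\varphi_f(z,\cdot)$ lies in the range of $\Pi_q$. Bessel's inequality therefore yields
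\begin{equation}\label{eq:bessel}
c_U^2\sum_{f\in\cH_k(q)}\frac1{\|f\|^2}\Big|\sum_nb_n\lambda_f(n)\Big|^2\le\int_{\mathfrak F}\cB_q(\alpha_z)\,d\mu .
\end{equation}

We have $K_q=K_{q_0}K_{q_1}$. If $(\chi_i)$ is an orthonormal basis of the range of $\Pi_{q_0}$, then
\[
\cB_q(\alpha)=\sum_i\cB_{q_1}(\chi_i\alpha),\qquad\sum_i|\chi_i|^2=\frac{K_{q_0}(0)}{\nu(q_0)}=\frac{q_0}{\nu(q_0)}.
\]
We drop the condition that $q_1$ is square-free, and apply Proposition \ref{prop:lattice} to each $\chi_i\alpha_z$, with $Q/q_0$ and $\delta/3$ in place of $Q$ and $\delta$. For $\Omega$ and $Q$ large in terms of $\epsilon$ and $\delta$, this gives
\[
\sum_{\substack{Q<q_0q_1\le\Omega Q\\(q_1,P)=1}}\frac1{q_0q_1}\int_{\mathfrak F}\cB_{q_0q_1}(\alpha_z)\,d\mu\le(1+\epsilon)\frac{\phi(P)}P\frac{\log\Omega}{\nu(q_0)}c_U\|b\|^2 .
\]
Combining this with \eqref{eq:bnorm}, \eqref{eq:harm} and \eqref{eq:bessel}, and summing over $q_0\mid P$, we find that
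\[
\mathcal M\Big\langle\one_\cG\Big|\sum_na_n\lambda_f(n)\Big|^2\Big\rangle\le(1+O(\epsilon))\frac{k-1}{12}\log\Omega\prod_{p\mid P}\Big(1-\frac1p\Big)\Big(1+\frac{p-1}{p^2}\Big)\|a\|^2 .
\]
By \eqref{eq:mass}, the right side is $(1+O(\epsilon))\mathcal M\|a\|^2$. \qed

\section{Proof of Proposition \ref{prop:lattice}}\label{sec:prooflattice}

In this section implied constants depend at most on $\delta$, $B$ and $P$. Put $D=Q^{1-\delta}$, and let $Y\ge Q$ be a parameter which represents the size of the modulus. We shall use the Dirichlet series
\[
Z_d(s)=\sum_{j\ge1}\frac{\nu(d)}{\nu(dj)}j^{-s}=\zeta(1+s)E_d(s),\qquad E_d(s)=\prod_{p\nmid d}\Big(1-\frac{p^{-1-s}}{p+1}\Big).
\]
The product $E_d(s)$ converges absolutely for $\tRe s>-1$, and is bounded uniformly in $d$ on each half-plane $\tRe s\ge\sigma>-1$. For $m\in\mathbb Z$ and $\tRe s<1$, let
\[
\gamma_m(s)=\frac1\pi\int_0^\pi|\sin\theta|^{-s}e^{-2im\theta}d\theta .
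\]
This is holomorphic, it is bounded on vertical lines, and $\gamma_m(0)=\one_{m=0}$. On $\tRe s=-5/4$, two integrations by parts give $\gamma_m(s)\ll|s|^2/(1+m^2)$.

\subsection{Choice of the weight}
Let $V(y)=(y^{-3/2}+y^{1+\delta})^{-1}$. With $\lambda=5/2+\delta$, its Mellin transform is $\widetilde V(s)=\pi/(\lambda\sin(\pi(s+\frac32)/\lambda))$. This decays exponentially on vertical lines, and its only poles in $|\tRe s|\le7/4$ are simple ones at $-3/2$ and $1+\delta$. Call $\Theta(s)$ \emph{admissible} if it is holomorphic and polynomially bounded in $|\tRe s|\le7/4$. Moving the contour to one edge of this strip shows that
\begin{equation}\label{eq:compare}
\frac1{2\pi i}\int_{(1/2)}\Theta(s)\widetilde V(s)y^{-s}ds\ll V(y),
\end{equation}
with a constant that depends only on $\delta$ and the polynomial bound.

Call a function of $s$ \emph{positive} if it is of the form $\int_0^\infty t^sd\mu(t)$ for a nonzero measure $\mu\ge0$, the integral converging on $\tRe s=1/2$. Products of positive functions are positive. For $\tRe u>-1$ we have
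\[
\eta(u):=(u-1)\zeta(u)\Gamma(u+1)=\int_0^\infty t^u\frac{d^2}{dt^2}\Big(\frac t{e^t-1}\Big)dt ,
\]
and $t/(e^t-1)$ is convex. So $\eta(1-s)$ and $\eta(2-s)$ are positive. So are $\Gamma(2-s)$, $\Gamma(3-s)$ and $\frac{\pi s/2}{\sin(\pi s/2)}=\Gamma(1+\frac s2)\Gamma(1-\frac s2)$. We define the weight $w$ by
\[
\widetilde w(s)=c_0\widetilde V(s)\,\frac{\pi s/2}{\sin(\pi s/2)}\,\eta(2-s)\Gamma(2-s),
\]
where $c_0>0$ is chosen so that $\widetilde w(1)=1$. Then $w\ll V$ by \eqref{eq:compare}. Also $w\gg V$, because $w$ is the multiplicative convolution of $V$ with a positive measure. Put $w_Y(q)=Y^{-1}w(q/Y)$.

For admissible $\Theta$, define
\[
\kappa_{d,m}(Y;\Theta)=-\frac1{2\pi iY}\int_{(1/2)}\Theta(s)\widetilde w(s)Z_d(-s)\gamma_m(s)\Big(\frac{X^2}{dY}\Big)^{-s}ds ,
\]
and write $\kappa_{d,m}(Y)=\kappa_{d,m}(Y;1)$. The weight was chosen to make the following lemma true.

\begin{lem}\label{lem:positive}
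For all $d$ and $m$ we have $\kappa_{d,m}(Y)>0$ and $\kappa_{d,m}(Y;\Theta)\ll\kappa_{d,m}(Y)$, uniformly in $d,m,X,Y$. Moreover
\[
\kappa_{d,0}(Y)\gg Y^{-1}\min\{1,(dY/X^2)^{1+\delta}\}.
\]
\end{lem}

\begin{proof}
Let $G(t)=(1-t^2)/(1+t^2)^2$, which has $\widetilde G(s)=(1-s)\frac{\pi/2}{\sin(\pi s/2)}$ for $0<\tRe s<2$. The Poisson kernel gives
\[
G(t\sin\theta)=\frac{\partial}{\partial t}\frac t{1+t^2\sin^2\theta}=\sum_m\varrho_m(t)e^{2im\theta},
\]
where
\[
\varrho_m(t)=\frac d{dt}\bigg[\frac t{\sqrt{1+t^2}}\Big(\frac{\sqrt{1+t^2}-1}{\sqrt{1+t^2}+1}\Big)^{|m|}\bigg]>0 .
\]
By Fubini's theorem, $\widetilde G(s)\gamma_m(s)=\widetilde\varrho_m(s)$ on $\tRe s=1/2$, and this is a positive function. Next,
\[
\zeta(2-s)E_d(-s)=\prod_{p\mid d}\frac1{1-p^{s-2}}\prod_{p\nmid d}\Big(1+\frac1{p+1}\cdot\frac{p^{s-2}}{1-p^{s-2}}\Big)
\]
is a series in $n^s$ with non-negative coefficients and first term $1$. From the definitions,
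\[
-\widetilde w(s)Z_d(-s)\gamma_m(s)=c_0\widetilde V(s)\cdot\widetilde\varrho_m(s)\cdot\eta(1-s)\cdot\Gamma(3-s)\cdot\zeta(2-s)E_d(-s).
\]
Thus $Y\kappa_{d,m}(Y)$ is the value at $X^2/(dY)$ of the convolution of $V$ with a positive measure. To obtain $Y\kappa_{d,m}(Y;\Theta)$ we replace $V$ by the left side of \eqref{eq:compare}. This proves the first two claims.

For the last claim, keep only the first term of the series $\zeta(2-s)E_d(-s)$. Since $\varrho_0(t)=(1+t^2)^{-3/2}$, the convolution of $V$ with $\varrho_0$ is $\gg\min\{1,y^{-1-\delta}\}$. This bound survives convolution with the two remaining fixed positive measures.
\end{proof}

\subsection{Switching divisors}
For $v$ in the annulus write $v=Xe^{u+i\theta}$ with $0\le u\le B$, so that $r=X^2e^{u+u'}|\sin(\theta-\theta')|$. For a function $F$ on $[0,2B]$, put
\[
\cB_{d,m}[F](\alpha)=\frac1{\nu(d)}\sum_{v,v'}K_d(r)e^{2im(\theta-\theta')}F(u+u')\alpha(v)\overline{\alpha(v')} .
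\]
The form $\cB_{d,m}=\cB_{d,m}[1]$ is positive semi-definite, and $\cB_{d,0}=\cB_d$.

Let $\mathcal I$ be the set of pairs $(d,m)$ with $m\ne0$ or $d\le D$. Define
\[
H_{d,m}(Y)=\begin{cases}\kappa_{d,m}(Y)&\text{if }(d,m)\in\mathcal I,\\ Y^{-1}\min\{1,(Y/d)^{1+\delta}\}&\text{if }m=0\text{ and }d>D.\end{cases}
\]
Let $\Delta(Y)$ be the least number such that
\[
\sum_{d,m}H_{d,m}(Y)\cB_{d,m}(\beta)\le\Delta(Y)\|\beta\|^2
\]
for all $\beta$ supported on the annulus. It is finite. Indeed, the annulus contains finitely many lattice points, and for $m\ne0$ a move to $\tRe s=-5/4$ shows that $\kappa_{d,m}(Y)\ll_{X,Y}d^{-5/4}m^{-2}$.

\begin{lem}\label{lem:separate}
Suppose that $|F^{(j)}_{d,m}|\le cH_{d,m}(Y)$ on $[0,2B]$ for $j=0,1,2$. Then
\[
\sum_{d,m}|\cB_{d,m}[F_{d,m}](\alpha)|\le c(1+B)^2\Delta(Y)\|\alpha\|^2 .
\]
If every $F_{d,m}(0)=0$, then $(1+B)^2$ may be replaced by $2B+B^2$.
\end{lem}

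\begin{proof}
Write
\[
F(u+u')=F(0)+\int_0^BF'(x)(\one_{u>x}+\one_{u'>x})\,dx+\int_0^B\!\!\int_0^BF''(x+x')\one_{u>x}\one_{u'>x'}\,dx\,dx'.
\]
Then apply Cauchy's inequality to the forms $\cB_{d,m}$, evaluated at $\alpha$ and its truncations.
\end{proof}

Define
\begin{gather*}
W_d(Y)=\sum_{j\ge1,\ (dj,P)=1}\frac{\nu(d)}{\nu(dj)}w_Y(dj),\\
M_d(s)=\prod_{p\mid(d,P)}(1-p^{-s})\prod_{p\mid P,\ p\nmid d}\Big(1-\frac1{p+1-p^{s-1}}\Big).
\end{gather*}
The functions $M_d$ are admissible uniformly in $d$, and $M_d(1)=\phi(P)/P$ for every $d$.

\begin{lem}\label{lem:identity}
Let $F_{d,m,Y}(x)=\kappa_{d,m}(Y;M_d(s)e^{-sx})$. Then
\begin{multline*}
\sum_{d>D}W_d(Y)\cB_d(\alpha)+\sum_{(d,m)\in\mathcal I}\cB_{d,m}[F_{d,m,Y}](\alpha)\\
=\Big(\frac{\phi(P)}P+O\big(Q^{-\delta/2}(1+\Delta(Y))\big)\Big)\|\alpha\|^2 .
\end{multline*}
\end{lem}

\begin{proof}
By \eqref{eq:K}, for every $r\ge0$,
\begin{equation}\label{eq:primal}
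\sum_{q\mid r,\ (q,P)=1}w_Y(q)=\sum_d\frac{K_d(r)}{\nu(d)}W_d(Y).
\end{equation}
For $r=0$ this equals $\phi(P)/P+O(1/Y)$. For $r\ge1$ we pass to the complementary divisor. If $\tRe s=-5/4$, then
\[
\sum_{\substack{q\mid r\\(q,P)=1}}q^{-s}=r^{-s}\sum_{n\mid r}n^s\prod_{p\mid(n,P)}(1-p^{-s})=r^{-s}\sum_d\frac{K_d(r)}{\nu(d)}d^sZ_d(-s)M_d(s).
\]
The first equality is checked one prime at a time. The second follows from \eqref{eq:K} by computing Euler factors. Hence for $r\ge1$, \eqref{eq:primal} also equals $\sum_dK_d(r)W_d^*(r)/\nu(d)$, where
\[
W_d^*(r)=\frac1{2\pi iY}\int_{(-5/4)}\widetilde w(s)Z_d(-s)M_d(s)\Big(\frac r{dY}\Big)^{-s}ds .
\]
As $W_d^*(0)=0$, we obtain for all $r\ge0$ the identity
\begin{equation}\label{eq:delta}
\sum_d\frac{K_d(r)}{\nu(d)}\big(W_d(Y)-W_d^*(r)\big)=\Big(\frac{\phi(P)}P+O(1/Y)\Big)\one_{r=0}.
\end{equation}

We multiply \eqref{eq:delta} by $\alpha(v)\overline{\alpha(v')}$, sum over $v$ and $v'$, and expand
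\[
W_d^*(X^2e^x|\sin\theta|)=\sum_mC_{d,m}(x)e^{2im\theta}.
\]
Here $C_{d,m}(x)$ is given by the integral for $W_d^*(X^2e^x)$ with a factor $\gamma_m(s)$ inserted, and the sums over $d$ and $m$ converge absolutely. Move the contour to $\tRe s=1/2$. The only possible pole is that of $\zeta(1-s)$ at $s=0$, so
\[
-C_{d,m}(x)=F_{d,m,Y}(x)-\one_{m=0}\,\mathcal R_d,\qquad\mathcal R_d=Y^{-1}\widetilde w(0)E_d(0)M_d(0).
\]
We use this for $(d,m)\in\mathcal I$. It then remains to show that two kinds of terms are errors: the $W_d(Y)-\mathcal R_d$ for $d\le D$, and the $C_{d,0}$ for $d>D$.

Suppose $d\le D$. If $(d,P)>1$, then $W_d(Y)=\mathcal R_d=0$. Otherwise
\[
W_d(Y)=\frac1{2\pi iY}\int_{(1/2)}\widetilde w(s)Z_d(s)\prod_{p\mid P}\frac{1-p^{-1-s}}{1-p^{-1-s}/(p+1)}\Big(\frac dY\Big)^{-s}ds .
\]
At $s=0$ the product over $p\mid P$ is $\prod(p^2-1)/(p^2+p-1)=M_d(0)$, so the pole there contributes exactly $\mathcal R_d$. We move to $\tRe s=-1+\delta/2$ and use Lemma \ref{lem:positive} and $X\le D\le Y^{1-\delta}$. This gives
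\[
\frac{|W_d(Y)-\mathcal R_d|}{H_{d,0}(Y)}\ll\Big(\frac dY\Big)^{1-\delta/2}\Big(1+\Big(\frac{X^2}{dY}\Big)^{1+\delta}\Big)\ll Q^{-\delta/2},
\]
the first term being largest at $d=D$ and the second at $d=1$.

Suppose $d>D$. Estimating on the line $\tRe s=-5/4$, we have for $j\le2$ that
\[
C_{d,0}^{(j)}(x)\ll Y^{-1}\Big(\frac{X^2}{dY}\Big)^{5/4}\ll Q^{-\delta/2}H_{d,0}(Y).
\]
Both kinds of terms are now bounded by Lemma \ref{lem:separate}.
\end{proof}

\subsection{A bound of the right order}

\begin{lem}\label{lem:order}
We have $\Delta(Y)\ll1$ for all $Y\ge Q$.
\end{lem}

\begin{proof}
Suppose first that $B\le1$, and take $P=1$ in Lemma \ref{lem:identity}. The implied constants in this paragraph depend only on $\delta$. For $d>D$ we have $W_d(Y)\gg H_{d,0}(Y)$. When $d\ge Y$ this follows from the term $j=1$. When $d<Y$ it follows from the terms $Y/d\le j\le2Y/d$, since $\nu(dj)\le\nu(d)\nu(j)$. Next write
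\[
F_{d,m,Y}(x)=\kappa_{d,m}(Y)+\kappa_{d,m}(Y;e^{-sx}-1).
\]
The last term vanishes at $x=0$. By Lemma \ref{lem:positive}, it and its first two derivatives are $O(\kappa_{d,m}(Y))$. So Lemmas \ref{lem:separate} and \ref{lem:identity} give
\[
\sum_{d,m}H_{d,m}(Y)\cB_{d,m}(\alpha)\ll\big(1+(B+Q^{-\delta/2})\Delta(Y)\big)\|\alpha\|^2 .
\]
Take the supremum over $\alpha$. Since $\Delta(Y)$ is finite, it follows that $\Delta(Y)\ll1$ once $B$ is sufficiently small and $Q$ is sufficiently large in terms of $\delta$.

For general $B$, cut the annulus into $O(1)$ such thin annuli and use the triangle inequality. By Lemma \ref{lem:positive}, replacing $X$ by a comparable radius changes each $\kappa_{d,m}(Y)$ by at most a bounded factor.
\end{proof}

\subsection{Averaging over the size of the modulus}
We integrate the identity of Lemma \ref{lem:identity} over $Q\le Y\le\Omega Q$ against $dY/Y$. Since $M_d(1)=\phi(P)/P$, we can write
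\[
M_d(s)e^{-sx}=e^{-x}\Big(\frac{\phi(P)}P+(s-1)\Theta_{d,x}(s)\Big).
\]
Here $\Theta_{d,x}$ and its first two derivatives in $x$ are admissible, uniformly in $d$ and in $x\in[0,2B]$. From the definition of $\kappa_{d,m}$,
\[
Y\frac{\partial}{\partial Y}\kappa_{d,m}(Y;\Theta)=\kappa_{d,m}(Y;(s-1)\Theta).
\]
Consequently
\begin{multline*}
\int_Q^{\Omega Q}F_{d,m,Y}(x)\frac{dY}Y=e^{-x}\frac{\phi(P)}P\int_Q^{\Omega Q}\kappa_{d,m}(Y)\frac{dY}Y\\
+e^{-x}\big(\kappa_{d,m}(\Omega Q;\Theta_{d,x})-\kappa_{d,m}(Q;\Theta_{d,x})\big).
\end{multline*}
The first term on the right contributes a non-negative amount, because $\kappa_{d,m}(Y)>0$ and $\cB_{d,m}[e^{-x}](\alpha)=\cB_{d,m}(e^{-u}\alpha)\ge0$. We discard it. By Lemmas \ref{lem:positive}, \ref{lem:separate} and \ref{lem:order}, the two boundary terms contribute $O(\|\alpha\|^2)$, with a constant independent of $\Omega$. Also $W_q(Y)\ge w_Y(q)$ when $(q,P)=1$. Therefore
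\[
\sum_{\substack{q>D\\(q,P)=1}}\cB_q(\alpha)\int_Q^{\Omega Q}w_Y(q)\frac{dY}Y\le\Big(\Big(\frac{\phi(P)}P+O(Q^{-\delta/2})\Big)\log\Omega+O(1)\Big)\|\alpha\|^2 .
\]
Finally, $\int_0^\infty w=1$ and $w\ll V$. So for $Q<q\le\Omega Q$,
\[
\int_Q^{\Omega Q}w_Y(q)\frac{dY}Y=\frac1q\int_{q/(\Omega Q)}^{q/Q}w(y)\,dy=\frac1q+O\big(H_{q,0}(Q)+H_{q,0}(\Omega Q)\big).
\]
By Lemma \ref{lem:order}, the error term again contributes $O(\|\alpha\|^2)$. This proves Proposition \ref{prop:lattice}, and with it Proposition \ref{prop:main} and Theorem \ref{thm:main}. \qed

\section{Proof of Corollary \ref{cor}}

We keep the notation of \S\ref{sec:setup}. We have $N_f^d(T)\ge n_1+n_2$. Adding \eqref{eq:count0} and \eqref{eq:count} gives
\[
4N_f^d(T)\ge(6+o(1))\cN-2\|A\|^2 .
\]
Part (1) follows from \eqref{eq:HS}, since $(3-1.06794)/2>0.966$.

For part (2), Theorem \ref{thm:main} and positivity give
\[
\av{\one_\pm(f)\big(N_f(T)-N_f^*(T)\big)}\le(0.068+o(1))\cN,
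\]
while $\av{\one_\pm(f)N_f(T)}\sim\cN/2$.

For part (3), let $x_f=N_f^*(T)-0.93N_f(T)$, so that $x_f\ll\cN$. As $\int_{q/2}^qY^{-3}dY=3/(2q^2)$, we have
\[
\int_Q^{\Omega Q}\sumb_{Y<q\le2Y}\ \sum_{f\in\cH_k(q)}x_f\,\frac{dY}{Y^3}=\frac32\mathcal M\av{x_f}+O(\cN).
\]
The error comes from the levels within a factor $2$ of $Q$ or $\Omega Q$, and for large $Q$ its constant is independent of $\Omega$. By Theorem \ref{thm:main} and \eqref{eq:mass}, the main term is $\gg\cN\log\Omega$. So the integral is positive when $\Omega$ is large, and the integrand is positive for some $Y$. \qed

\end{document}
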